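# Folded hyperkähler metrics and spectral curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** N. Hitchin conjectured that folded hyperkähler metrics form a Hitchin component for $SL(\infty,\mathbb R)$, and O. Biquard constructed this component near the standard metric. We prove a global result: every spectral curve, of any degree and with any singularities, determines exactly one such metric.

## Introduction

Let $\Sigma$ be a compact Riemann surface of genus at least 2, with canonical bundle $K$. The surface $Y=T^*\Sigma$, whose points we write $w\,dz$, carries the holomorphic symplectic form $\omega^c=\omega_2+i\omega_3=dw\wedge dz$. A Kähler form $\omega_1$ completes it to a hyperkähler triple when
$$\omega_1^2=\tfrac12\,\omega^c\wedge\overline{\omega^c}.\tag{1}$$

Let $D=\{\rho>0\}\Subset Y$ be a smoothly bounded domain with connected complement. We call $(D,\omega_1)$ a *folded domain* if $\omega_1$ solves (1) on $D$ and extends to the double $\{x^2=2\rho\}$ as a smooth form, odd under $x\mapsto-x$. Its *mass* $\tau$ and its *invariants* $p_n\in H^0(\Sigma,K^n)$ are the fibre integrals
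$$\pi\tau=\int_{D/\Sigma}\omega_1,\qquad p_n=\frac1{\pi\tau}\Big(\int_{D/\Sigma}w^n\omega_1\Big)dz^n .$$
A dilation of the fibres changes the mass at will.

Hitchin [Hit] showed that folded disc bundles are the Higgs bundle description of flat $SL(\infty,\mathbb R)$-connections. He conjectured that they form an infinite-dimensional Teichmüller space, in which the $p_n$ determine the metric. Two families are known:

- the bundles of ellipses coming from $SL(2,\mathbb R)$, parametrized by $H^0(\Sigma,K^2)$, among which is the standard round disc bundle [Hit];
- the small deformations of the standard domain, which Biquard [Biq, Théorème 2] parametrized by a neighbourhood of $0$ in a completion of $\bigoplus_{n\ge2}H^0(\Sigma,K^n)$.

Our first result has no smallness hypothesis.

**Theorem 1.** *Let $\tau>0$ and $N\ge2$, and let $a_n\in H^0(\Sigma,K^n)$, $2\le n\le N$, be arbitrary. Let $w_1,\dots,w_N$ be the sheets of the spectral curve*
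$$S=\{w^N+a_2w^{N-2}+\dots+a_N=0\}.$$
*There is exactly one folded domain of mass $\tau$ with*
$$(n+1)\,p_n=\frac1N\sum_{i=1}^N w_i^n\,dz^n\quad\text{for all }n\ge1 .$$
*It is a bundle of star-shaped discs containing $S$. Its boundary is smooth, strictly pseudoconcave and transverse to the rays, and it depends continuously on $(a_n)$ in the $C^1$ topology.*

So for every $N$ the whole Hitchin base of $SL(N,\mathbb R)$ injects into the component of the standard domain. For $N=2$ we recover the ellipses. By Newton's identities, any finite list $p_2,\dots,p_N$ can be prescribed. Uniqueness holds with no assumption on the topology of the fibres.

The curve can be replaced by a closed positive $(1,1)$-current $T$ with compact support, cohomologous to the zero section. Its slices in the fibres are probability measures, with moments $m_n(T)\in H^0(\Sigma,K^n)$. Let $E_T$ be the union of the segments joining the zero section to $\operatorname{supp}T$. We say that a folded domain is *generated by $T$* if it contains $E_T$ and $(n+1)p_n=m_n(T)$ for all $n$.

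**Theorem 2.**
1. *For each $T$ there is $\tau(T)\in[0,\infty)$ such that $T$ generates a folded domain of mass $\tau$ if and only if $\tau>\tau(T)$. This domain is a star-shaped disc bundle, with boundary as in Theorem 1.*
2. *Two folded domains generated by currents, with the same mass and the same invariants, are equal.*

One might hope that every sequence $(p_n)$ occurs, as it does in finite rank. This is false.

**Theorem 3.** *Fix the mass, and use hyperbolic norms.*
1. *Let $D$ be a domain of Theorem 1 or 2, with invariants $(p_n)$, containing the closed disc bundle of radius $r$. If $\sum_n r^{-n}\|p_n'-p_n\|_\infty$ is small enough, then $(p'_n)$ are the invariants of a folded disc bundle.*
2. *For each $N$, the sequences $(p_1,\dots,p_N,0,0,\dots)$ that are invariants of folded domains form a bounded set.*

The first part extends the local existence theorem of [Biq] to all our domains, for data that are analytic across the boundary. It does not recover the deformations of finite regularity allowed there. We also fall short of Hitchin's uniqueness statement in full generality.

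**Question.** Do the mass and the invariants determine every folded disc bundle, including those not covered by Theorems 1 and 2?

Biquard observed that (1) is a free boundary problem for the Monge–Ampère equation. We treat it as an obstacle problem, in analogy with quadrature domains in the plane [Sak]. The use of the radial derivative for star-shaped domains also comes from potential theory, where it goes back to Novikov.

The main difficulty is the smoothness of the free boundary. For the real Monge–Ampère equation this was studied by Savin [Sav1] and by Huang, Tang and Wang [HTW], using convexity. The complex problem was raised by Dinew and Dinew [DD]. Our improvement of flatness follows the scheme of Savin [Sav2] and De Silva [DS], applied to the Heisenberg model and dilations of [Biq].

Section 1 rewrites the problem in terms of a potential and states two local regularity theorems. Sections 2 and 3 treat the obstacle problem and uniqueness. Sections 4 and 5 are the two halves of a continuity method, and Section 6 proves Theorems 1–3. The proofs of the regularity theorems are postponed to Section 7.

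## 1. The potential and the geometry at the boundary

Let $\sigma|dz|^2$ be the hyperbolic metric, so that $(\log\sigma)_{z\bar z}=\sigma/2$, and put $|w|_\sigma^2=|w|^2/\sigma$. Compactify $Y$ to $\overline Y=Y\cup\Sigma_\infty$. The form $\chi=i\partial\bar\partial\log(\sigma+|w|^2)$ is semipositive on $\overline Y$ and Kähler on $Y$, which is the ample locus of its class.

A *potential of mass $\tau$* is a system of local plurisubharmonic (psh) functions $u=\tau\log(\sigma+|w|^2)+\psi$, where $\psi$ is $\tau\chi$-psh on $\overline Y$. It is *bounded* if $\psi$ is. We then write $\mathrm{MA}(u)$ for its Bedford–Taylor measure, normalized to equal $\det(u_{i\bar j})\,dV$ where $u$ is smooth. Here $dV$ is Lebesgue measure in $(z,w)$, which is globally defined. The total mass of $\mathrm{MA}(u)$ depends only on $\tau$.

A current $T$ as in the introduction equals $\frac i{2\pi}\partial\bar\partial\ell_T$ for a potential $\ell_T$ of mass 1. The function $\ell_T-\log|w|^2$ is pluriharmonic near $\Sigma_\infty$, hence constant on it, and we take this constant to be $0$. On each fibre $\ell_T$ is then the logarithmic potential of the slice of $T$. Near infinity,
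$$\ell_T=\log|w|^2-2\operatorname{Re}\sum_{n\ge1}\frac{m_n(T)}{nw^n}.\tag{2}$$

**Lemma 4.** *A folded domain has a $C^1$ bounded potential $u$ with $\frac i2\partial\bar\partial u=1_D\,\omega_1$ and $\mathrm{MA}(u)=1_D\,dV$. Near infinity, $u/\tau$ is given by (2) with $p_n$ in place of $m_n$.*

*Proof.* Oddness gives $\omega_1=O(\rho^{-1/2})$ and $d\rho\wedge\omega_1=O(\rho^{1/2})$. So if $\chi_\eta$ is a cutoff function of $\rho/\eta$, then $d\chi_\eta\wedge\omega_1\to0$ in $L^1$ as $\eta\to0$. Hence $1_D\omega_1$ is closed. Since $H^2_c(Y)=\mathbb R$, the preceding discussion applies to a multiple of it.

The Euclidean Laplacian of $u$ is $O(|\rho|^{-1/2})$, so $u$ is $C^1$ by Morrey's estimate. Stokes' formula for $\chi_\eta\,\bar\partial u\wedge\partial\bar\partial u$, applied locally, then shows that $\mathrm{MA}(u)$ does not charge $\partial D$. Finally, (1) reads $\det(u_{i\bar j})=1$. ∎

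Put $F(t)=\frac13(2t_+)^{3/2}$. Where $\rho>0$, the complex Hessian of $F(\rho)$ has determinant
$$J(\rho)=\rho_{z\bar z}|\rho_w|^2+\rho_{w\bar w}|\rho_z|^2-2\operatorname{Re}(\rho_{z\bar w}\rho_{\bar z}\rho_w)+2\rho\det(\rho_{i\bar j}).\tag{3}$$
If $\rho$ is smooth and $F(\rho)$ is psh, then $\mathrm{MA}(F(\rho))=1_{\{\rho>0\}}J(\rho)\,dV$. Indeed this measure is a constant multiple of the differential of the Lipschitz form $\rho_+\bar\partial\rho\wedge\partial\bar\partial\rho$.

A *local solution* is a continuous psh function $\phi\ge0$ on an open subset of $\mathbb C^2$ such that $\mathrm{MA}(\phi)\le dV$, with equality on $D=\{\phi>0\}$. A point of $\partial D$ is a *fold point* if $\phi=F(\rho)$ near it, with $\rho$ smooth and $d\rho\neq0$.

At a fold point $J(\rho)=1$, so $\partial D$ is strictly pseudoconcave, and in particular contact. Moreover $\frac i2\partial\bar\partial\phi=\frac i2d(x\,\bar\partial\rho)$ is smooth and odd on the double. These are the folds of [Hit, Biq]. The Heisenberg model is $F(\rho_0)$, where
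$$\rho_0=w+\bar w+|z|^2 .$$
The standard domain of mass $\tau$ is $\{|w|_\sigma<\tau/2\}$. On it
$$u=\tau\log|w|^2+\int_{|w|_\sigma^2}^{\tau^2/4}\sqrt{\tau^2-4s}\,\frac{ds}s ,$$
and the integral has the form $F(\rho)$ near the boundary.

Let $u$ be a smooth psh solution of $\det(u_{i\bar j})=1$. Let $g$ be its Ricci-flat metric and $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. Differentiating the equation and using $g^{i\bar j}u_{w\bar j}=\delta^i_w$, we get
$$\Delta u=2,\qquad \Delta u_w=0,\qquad \Delta(wu_w)=1,\tag{4}$$
$$|dz|^2=|\bar\partial u_w|^2=u_{w\bar w},\qquad |dw|^2=u_{z\bar z}.\tag{5}$$
For a positive solution $\phi$ we write
$$q=|\partial\phi|^2/\phi,\qquad v=\phi_w,\qquad L=\Delta+v^{-1}\partial_w+\bar v^{-1}\partial_{\bar w}.$$
Since $\Delta\log v=-v_w/v^2$ and $|v|^2\le|\partial\phi|^2\phi_{w\bar w}$, we have
$$L\arg v=0,\qquad L\log|v|=\frac{\phi_{w\bar w}}{|v|^2}\ge\frac1{q\phi},\qquad L\log\phi=\frac{4-q}\phi,\tag{6}$$
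$$\Delta\phi^a=a\phi^{a-1}\big(2-(1-a)q\big),\qquad L\phi^a=a\phi^{a-1}\big(4-(1-a)q\big).\tag{7}$$
Near a fold point, $q=3-6\rho\det(\rho_{i\bar j})$.

We use four standard results.

- **(R1)** [BT] Let $\phi,\phi'$ be psh on a bounded open subset of $\mathbb C^2$ and continuous on its closure. If $\phi'\le\phi$ on the boundary and $\mathrm{MA}(\phi')\ge\mathrm{MA}(\phi)$ on $\{\phi'>\phi\}$, then $\phi'\le\phi$.
- **(R2)** [CY] A positive harmonic function $h$ on a relatively compact Ricci-flat ball of radius $r$ satisfies $|d\log h|\le C/r$ at the centre.
- **(R3)** [W2] For smooth psh solutions of $\det(u_{i\bar j})=1$, bounds on $u$ and $u_{z\bar z}+u_{w\bar w}$ give interior bounds on all derivatives.
- **(R4)** [Sav2, W1] If continuous psh solutions of $\mathrm{MA}=dV$ converge uniformly to a smooth one, then on each compact subset they are eventually smooth and converge smoothly.

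The next two theorems are proved in Section 7.

**Theorem 5.** *Let local solutions $\phi_k$ converge uniformly to $\phi$ near a fold point of $\phi$. Then, in a fixed neighbourhood of that point and for large $k$, the free boundary of $\phi_k$ consists of fold points. It converges in $C^1$ to that of $\phi$.*

**Theorem 6.** *Let $\phi$ be a local solution near $0$, smooth in $D$, with $\phi(0)=0$ and $(0,t)\in D$ for small $t>0$. Suppose that in $D$:*

*(a) $q\le q_0<4$;*

*(b) $v\ne0$ and $|\arg v|\le\theta_0<\pi/2$;*

*(c) $\phi\,(\phi_{z\bar z}+\phi_{w\bar w})$ tends to $0$ at the origin.*

*Then the origin is a fold point.*

## 2. The obstacle problem

We need the following facts about a semipositive class of positive volume on a compact Kähler surface. A bounded potential is determined up to a constant by its Monge–Ampère measure, and every bounded density of the right mass occurs [EGZ, Proposition 1.4 and Theorem A]. The solution is continuous on the ample locus [DDG, Theorem D]. For uniformly bounded densities, $L^1$ convergence of the potentials implies uniform convergence [EGZ, Proposition 3.3].

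**Lemma 7.** *Let $u,u'$ be potentials in such a class, where $u$ is bounded and $\mathrm{MA}(u)$ has bounded density. Suppose that $\mathrm{MA}(u')\ge\mathrm{MA}(u)$ on $\{u'>u\}$. Then either $u'\le u$, or $u'-u$ is a positive constant.*

*Proof.* We may replace $u'$ by $\max(u',u-1)$, which also gives the hypothesis its meaning when $u'$ is unbounded. Demailly's inequality gives
$$\mathrm{MA}(\max(u,u'))\ge1_{\{u'>u\}}\mathrm{MA}(u')+1_{\{u'\le u\}}\mathrm{MA}(u)\ge\mathrm{MA}(u).$$
The total masses agree, so equality holds and $\max(u,u')-u$ is constant. ∎

Let $o$ be a potential on $Y$. Let $\nu$ be a measure with bounded density with respect to $dV$, whose total mass (possibly infinite) exceeds the Monge–Ampère mass of the class. A *supersolution* for $(o,\nu)$ is a bounded potential $u\ge o$ such that $\mathrm{MA}(u)\le\nu$ and $\mathrm{MA}(u)$ has compact support in $Y$. It is a *solution* if moreover $\mathrm{MA}(u)=\nu$ on $\{u>o\}$.

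**Lemma 8.** *A solution lies below every supersolution. In particular it is unique, and it is $1$-Lipschitz in $o$ for the sup norm. It exists when $o$ is continuous on $Y$ and $\nu=1_B\,dV$, with $B$ a large closed disc bundle.*

*Proof.* Let $u$ be a solution and $u'$ a supersolution. On $\{u>u'\}$ we have $\mathrm{MA}(u)=\nu\ge\mathrm{MA}(u')$. If $u-u'$ were a positive constant, then $\mathrm{MA}(u)=\nu$ would have the wrong mass. So $u\le u'$ by Lemma 7. The Lipschitz bound follows, because $u+\|o-o'\|_\infty$ is a supersolution for $o'$.

For existence, consider the densities $0\le f\le1_B$ of the right mass. They form a weakly compact convex subset of $L^2$. By the facts above, the normalized solution $u_f$ of $\mathrm{MA}(u_f)=f\,dV$ is continuous in $f$, from the weak topology to the sup norm. For each $k$, Schauder's theorem gives a fixed point of
$$f\longmapsto 1_B\big/\big(1+e^{-k(u_f+c-o)}\big),$$
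where the constant $c$ is determined by the mass.

The constants $c$ stay bounded as $k\to\infty$, since otherwise a subsequence of the fixed points would tend to $0$ or to $1_B$. So a subsequence of the potentials $u_f+c$ converges uniformly. Its limit $u$ has $\mathrm{MA}(u)\le\nu$, with $\mathrm{MA}(u)=\nu$ on $\{u>o\}$ and $\mathrm{MA}(u)=0$ on $\{u<o\}$. Lemma 7 gives $u\ge o$. ∎

## 3. Uniqueness

Let $\xi=w\partial_w+\bar w\partial_{\bar w}$. To a current $T$ we attach the potential
$$u_T(z,w)=\int_0^1\big(\ell_T(z,w/t)+\log t^2\big)dt=\int_0^1\big(\ell_T(z,w/t)-2\big)dt .$$
It is pluriharmonic off $E_T$, where $u_T-\xi u_T=\ell_T-2$. Its moments are $m_n(T)/(n+1)$. For $T=[S]/N$,
$$u_T=\frac1N\sum_i\int_0^1\log|w-tw_i|^2\,dt .$$

**Proposition 9.** *Let $D\supset\operatorname{supp}T$ be a folded domain of mass $\tau$ and potential $u$, with $(n+1)p_n=m_n(T)$. Put*
$$\phi=u-\tau u_T,\qquad G=u-\xi u-\tau(\ell_T-2).$$
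*Then $G>0$ on $D$, $\phi\ge0$, $D=\{\phi>0\}$, and $\phi(z,tw)/t$ is nonincreasing in $t$. Thus $u$ is the solution for $(\tau u_T,dV)$, and there is at most one such domain.*

*If $T=[S]/N$, the hypothesis $D\supset\operatorname{supp}T$ is automatic.*

*Proof.* Both $\phi$ and $G$ vanish near infinity. The function $G$ is pluriharmonic on the connected set $Y\setminus\overline D$, so it vanishes there. It is continuous near $\partial D$ by Lemma 4. By (4), $\Delta G=-\tau\Delta\ell_T$ on $D$, and this is a nonzero negative measure. Hence $G>0$ on $D$.

Integration along rays gives
$$t\,\phi(z,w/t)=\int_0^tG(z,w/s)\,ds .$$
This proves the monotonicity, and shows that $\phi\ge0$ everywhere and $\phi>0$ on $D$. On $Y\setminus\overline D$ the function $-\phi\le0$ is psh and vanishes near infinity, so it vanishes identically. By lower semicontinuity, $\phi=0$ on $\partial D$ as well. Lemma 8 now gives uniqueness.

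Now let $T=[S]/N$, without assuming $S\subset D$. The set $Y\setminus(\overline D\cup S)$ is still connected, so $G=0$ on it. A point of $S\setminus D$ would be a limit of points of this set. Along them $\ell_T\to-\infty$ while $u-\xi u$ stays bounded, a contradiction. ∎

We call $(T,\tau)$ *admissible* if $T$ generates a folded domain of mass $\tau$ whose boundary points are all fold points of $\phi$.

In that case $\partial D$ is transverse to the rays. Indeed, since $q=3+O(\rho)$, formula (7) shows that $\Delta\phi^{1/3}$ is bounded and that $\Delta\phi^{2/3}\to+\infty$ at the boundary. So $\phi^{1/3}+\phi^{2/3}$ is subharmonic near $\partial D$, and the maximum principle gives $G\ge c\phi^{1/3}$. As $G=\phi-\sqrt{2\rho}\,\xi\rho$, we obtain $\xi\rho<0$ on $\partial D$.

## 4. Deformations

**Proposition 10.** *Let $D$ be a folded domain with defining function $\rho$. Suppose that its potential is $u=u_e+F(\rho)$ on a neighbourhood $V$ of $\overline Y\setminus D$, with $u_e$ pluriharmonic. Let $f$ be a pluriharmonic function on $V$, vanishing on $\Sigma_\infty$, with $\|f\|_\infty$ small.*

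*Then there is a folded domain $D_f$ with the same property, whose exterior potential is $u_e+f$. Moreover $\partial D_f\to\partial D$ in $C^1$ as $f\to0$.*

*Proof.* Shrink $V$ so that $V\cap D$ is a collar $\{0<F(\rho)<2\delta\}$, and assume $|f|<\delta/2$. Define
$$o_f=\max(u_e+f,\,u-\delta)\ \text{ on }V,\qquad o_f=u-\delta\ \text{ elsewhere}.$$
This is a continuous potential, equal to $u_e+f$ where $F(\rho)<\delta/2$. Take $B\Supset D$, and let $u_f$ be the solution for $(o_f,1_BdV)$. For $f=0$ the solution is $u$. So $\|u_f-u\|_\infty\le\|f\|_\infty$ by Lemma 8.

Put $D_f=\{u_f>o_f\}$ and let $f\to0$. Each compact subset of $D$ eventually lies in $D_f$, and $u_f$ is smooth there by (R4). Near $\partial D$, and on the interior of $B\setminus D$, the function $u_f-o_f$ is a local solution converging to $F(\rho)$. Theorem 5 applies along $\partial D$.

By Lemma 13 below, $u_f-o_f$ eventually vanishes on each compact subset of the interior of $B\setminus D$. It is psh and nonnegative on $\overline Y\setminus\overline D$, so the maximum principle makes it vanish all the way to infinity. ∎

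Let $T_t$ be the image of $T$ under $w\mapsto tw$. The dilation $u\mapsto tu(z,w/t)+\text{const}$ preserves the equation. Hence $(T_t,\tau)$ is admissible if and only if $(T,\tau/t)$ is.

Apply Proposition 10 with $f=\tau(u_{T_t}-u_T)$ and $t\to1$. It shows that the set of admissible $\tau$ is open, and that the domain $D_\tau$ varies continuously. Apply it also to the standard domain, with $f=\tau(u_{T_t}-\log|w|^2)$ and $t\to0$. It shows that all large $\tau$ are admissible, and that $D_\tau$ exhausts $Y$ as $\tau\to\infty$.

## 5. A priori estimates

Suppose that $(T,\tau)$ is admissible for all $\tau>\tau_*>0$, with potential $u_\tau$. Then $u_\tau/\tau$ is the solution for $(u_T,\tau^{-2}dV)$, so it increases with $\tau$ by Lemma 8. As $\tau\downarrow\tau_*$, the domains $D_\tau$ therefore decrease, and $u_\tau/\tau$ converges uniformly. The limit is $u_*/\tau_*$, where $u_*$ is the solution for $(\tau_*u_T,dV)$.

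**Proposition 11.** *If $u_*>\tau_*u_T$ on $E_T$, then $(T,\tau_*)$ is admissible.*

*Proof.* Let $D=\{u_*>\tau_*u_T\}$. It is open, star-shaped and contained in every $D_\tau$. Choose compact sets $E',E''\subset D$ such that $E'$ is a neighbourhood of $E_T$ and $E''$ is a neighbourhood of $E'$. Constants below are independent of $\tau$ near $\tau_*$. We first work with $\phi=u_\tau-\tau u_T$, which satisfies $\phi\ge c$ on $E''$.

*Step 1: the bound on $q$.* Put $Q=|\partial\phi|^2$. Off $E_T$, in a unitary frame and with covariant derivatives,
$$Q_k=\phi_{ik}\phi_{\bar i}+\phi_k,\qquad \Delta Q=|\phi_{ik}|^2+2 .$$
At a critical point of $\log Q-f(\phi)$, the first identity gives $|\phi_{ik}|\ge|Qf'-1|$. Therefore
$$\Delta\big(\log Q-f(\phi)\big)\ge 3/Q-4f'-f''Q .$$
Take $f=\log\phi+\beta\phi$ with $\beta>0$. At an interior maximum of $qe^{-\beta\phi}$ we get $(q-1)(q-3)\le4\beta\phi q$, and so $q\le3+6\beta\phi$.

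Now $q=3$ on $\partial D_\tau$, and $(3+6s)e^{-s}\le6e^{-1/2}$ for $s\ge0$. So if $qe^{-\beta\phi}\le3$ on $\partial E'$, then
$$q\le6e^{-1/2}e^{\beta\phi}\quad\text{on }D_\tau\setminus E'.\tag{8}$$
Note that $6e^{-1/2}<4$.

*Step 2: the interior.* Let $\Lambda$ be the supremum on $E''$ of the trace of $g$ with respect to a fixed Hermitian metric. Near $\partial E'$ the function $\phi$ is bounded, so its Euclidean gradient is at most $C(1+\Lambda)$. Hence $q\le C(1+\Lambda)^3$ on $\partial E'$, and (8) holds with $\beta=C\log(2+\Lambda)$. We also take $\beta\ge1/c$.

A path from $E''$ to $\partial D_\tau$ crosses $\{0<\phi<1/\beta\}$, where $|d\sqrt\phi|\le C$. So the $g$-balls of radius $c\beta^{-1/2}$ centred in $E''$ are relatively compact in $D_\tau$.

Lift such a ball to the cotangent bundle of the unit disc, with its centre over $z=0$. By (R2), the bounded harmonic function $z$ has $|dz|^2\le C\beta$ on the half ball. On a proportionally smaller ball we then have $|z|\le\frac12$, so $w$ is bounded there, and $|dw|^2\le C\beta$ at the centre. By (5),
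$$\Lambda\le C\log(2+\Lambda).$$
Thus $\Lambda$ and $\beta$ are bounded. Since $E''$ can be taken arbitrarily large, (R3) shows that $u_\tau\to u_*$ smoothly on compact subsets of $D$.

*Step 3: the bound on $v$.* This is a gradient estimate in the manner of [Bł]. Since $1/q\ge(4-q)/4$, (6) gives
$$L\log\big(\sigma^{1/2}|v|\,\phi^{-1/4}\big)>0\quad\text{where }v\ne0 .$$
The function $\sigma^{1/2}|v|\phi^{-1/4}$ is globally defined and tends to $0$ at $\partial D_\tau$. So it attains its maximum on $\partial E'$, and
$$\sigma^{1/2}|v|\le C\phi^{1/4}\quad\text{on }D_\tau\setminus E'.\tag{9}$$

*Step 4: the limit.* From now on $\phi=u_*-\tau_*u_T$. It is a local solution off $E_T$, it is smooth in $D\setminus E_T$, and it satisfies (8) and (9). We check the hypotheses of Theorem 6 in the collar $U=\{0<\phi<\epsilon\}$. For small $\epsilon$, hypothesis (a) follows from (8).

The limit $G$ is nonnegative, superharmonic and not harmonic on the connected set $D$, so it is positive. On $U$, the functions $G=\phi-\xi\phi$ and $H=-2\operatorname{Im}(wv)$ are harmonic by (4), and they tend to $0$ at $\partial D$ by (9). By (7), $\phi^{1/2}$ is subharmonic there. The maximum principle gives
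$$|H|+\phi^{1/2}\le CG\quad\text{on }U .$$
After shrinking $\epsilon$ we have $\phi\le G/2$. So $-2wv=G-\phi+iH$ lies in a sector of half-angle less than $\pi/2$. Near a boundary point $(z_0,w_0)$, choose the coordinate $z$ so that $w_0<0$. Then (b) holds.

We also have $\xi\phi\le-c\phi^{1/2}$ on $U$. If a ray leaves $D$ at radius $R$, integration gives $\phi^{1/2}\ge\min(\epsilon^{1/2},c\log(R/|w|_\sigma))$ on the part of the ray inside $D$. Since $\phi$ is continuous near $\partial D$, the function $R$ is upper semicontinuous on the set of rays. It is lower semicontinuous because $D$ is open. So $\partial D$ is the graph of $R$, and $(z_0,w_0+t)\in D$ for small $t>0$.

It remains to prove (c). Let $P\to(z_0,w_0)$ in $D$, and let $B_P$ be the $g$-ball of centre $P$ and radius $c\sqrt{\phi(P)}$. By (a), $\phi$ is comparable to $\phi(P)$ on $B_P$. By (R2), $|dG|+|dH|\le CG/\sqrt\phi$. Since $\bar\partial(G+iH)=\bar\partial\phi-2w\,\bar\partial v$, (5) yields
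$$\phi\,|dz|^2=\phi\,\phi_{w\bar w}\le CG^2\longrightarrow0 .$$
In particular the projection of $B_P$ to $\Sigma$ shrinks to $z_0$.

Fix a small $\delta>0$. By (b), $\phi$ has a positive lower bound where $|w-w_0-\delta|\le c\delta$ and $z$ is near $z_0$. So $\log(|w-w_0-\delta|/c\delta)$ is eventually a positive harmonic function on $B_P$. Now (R2) and (5) give $\limsup\phi\,\phi_{z\bar z}(P)\le C\delta^2$. Letting $\delta\to0$ proves (c).

By Theorem 6, every point of $\partial D$ is a fold point. ∎

## 6. The Hitchin component for $SL(\infty,\mathbb R)$

For a spectral curve, the hypothesis of Proposition 11 always holds. We prove this by placing a bundle of Hitchin's ellipses around the segments that make up $E_T$.

**Lemma 12.** *If $T=[S]/N$, every supersolution $u$ for $(\tau u_T,dV)$ satisfies $u>\tau u_T$ on $E_T$.*

*Proof.* For $\zeta\in\mathbb C$ and $\eta\ge0$, let $\Psi(\zeta,\eta)$ be the mean of
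$$\log\big|\zeta-\sin\vartheta\cosh(\eta+i\varphi)\big|^2$$
over the round sphere with polar coordinates $(\vartheta,\varphi)$. It is a psh function of $(\zeta,\eta+i\eta')$ that does not depend on $\eta'$. By Archimedes' theorem, $\Psi(\zeta,0)=\frac12\int_{-1}^1\log|\zeta-s|^2ds$.

Put $\kappa=(1-(\operatorname{Re}\zeta/\cosh\eta)^2-(\operatorname{Im}\zeta/\sinh\eta)^2)_+^{1/2}$. The set $\{\kappa>0\}$ is an open ellipse with foci $\pm1$, and $\Psi$ is smooth on it. Jensen's formula in $\varphi$, and the projection of the area of the sphere, give respectively
$$\Psi_\eta=2\kappa,\qquad \Psi_{\zeta\bar\zeta}=\frac1{\kappa\sinh2\eta}\ \text{ on }\{\kappa>0\}.\tag{10}$$

Let $\tilde S$ be the normalization of a component of $S$ other than the zero section, and let $\gamma\,dz$ be the tautological section over it. Put $m=\tau/N$. We seek a function $\eta=\psi-\log|\gamma|_\sigma$, with $\psi$ smooth on $\tilde S$, such that
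$$8m^2\eta_{z\bar z}=|\gamma|^2\sinh2\eta .$$
In terms of $\psi$ this reads
$$i\partial\bar\partial\psi=\Big(\frac{e^{2\psi}-|\gamma|_\sigma^4e^{-2\psi}}{16m^2}-\frac14\Big)\,i\sigma\,dz\wedge d\bar z .$$
Large negative constants are subsolutions and large positive constants are supersolutions, so $\psi$ exists. The section $\gamma$ has zeros, because $\deg K>0$, and $\eta\to+\infty$ at them. The strong maximum principle gives $\eta>0$.

On the pullback of $Y$ to $\tilde S$, put $\zeta=2w/\gamma-1$ and
$$u_1=m\Psi(\zeta,\eta)+m\log|\gamma/2|^2 .$$
This function is psh, because $\eta$ is subharmonic and $\Psi_\eta\ge0$. Near the zeros of $\gamma$, the axes of the ellipses in the $w$-plane stay bounded above and below. So $u_1$ is locally bounded there and extends as a psh function. On $\{\kappa>0\}$, (10) gives
$$\det\big((u_1)_{i\bar j}\big)\ge\frac{4m^2}{|\gamma|^2}\,\Psi_{\zeta\bar\zeta}\,\Psi_\eta\,\eta_{z\bar z}=1 .$$

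Now $u'=\tau u_T+m(\Psi(\zeta,\eta)-\Psi(\zeta,0))$ is the sum of $u_1$ and the psh contribution of the other sheets. Up to finitely many fibres, $\{u'>u\}$ is contained in $\{\kappa>0\}$. Hence $\mathrm{MA}(u')\ge dV\ge\mathrm{MA}(u)$ on it. Since $u'\le u$ near infinity, Lemma 7, applied on the pullback of $\overline Y$, gives $u'\le u$ everywhere.

So $u>\tau u_T$ on the segment $[0,\gamma]$ whenever $\gamma\ne0$. Any remaining point of $E_T$ lies both on $S$ and on the zero section, and there $u_T=-\infty$. ∎

*Proof of Theorem 2.* Let $(\tau(T),\infty)$ be the largest half-line of admissible masses, which exists by Section 4. Suppose that $T$ generates a domain of mass $\tau_0\le\tau(T)$, with potential $u_0$. Put $\tau_*=\tau(T)$. By Proposition 9 and Lemma 8,
$$u_*/\tau_*\ge u_0/\tau_0>u_T\quad\text{on }E_T .$$
So $\tau(T)$ is admissible by Proposition 11. This contradicts openness, and proves the first part.

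Let $T$ and $T'$ have the same moments, and let both generate domains of mass $\tau_0$. For $\tau\ge\tau_0$, Proposition 9 shows that the folded domains $D_\tau$ and $D'_\tau$ coincide if and only if $E_{T'}\subset D_\tau$. The set of such $\tau$ is therefore open and contains all large $\tau$. It is closed because both domains vary continuously. So it contains $\tau_0$. ∎

*Proof of Theorem 1.* Let $T=[S]/N$. If $\tau(T)>0$, then Lemma 12 and Proposition 11 make $\tau(T)$ admissible, which contradicts openness. So $\tau(T)=0$, and the domain exists for every mass. Uniqueness is Proposition 9, and continuity in $(a_n)$ follows from Proposition 10. ∎

*Proof of Theorem 3.* The first part is Proposition 10, with $f=-2\tau\operatorname{Re}\sum(p'_n-p_n)/(nw^n)$.

For the second, analytic continuation shows that outside $\overline D$ and the zero section,
$$u_w/\tau=R(w):=w^{-1}+\sum_{n\le N}p_nw^{-n-1}.$$
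On each fibre, $u_w/\tau$ is the Cauchy transform of a probability measure. So the integral of its modulus over the unit disc is at most $2\pi$.

If the $p_n(z)$ are not all zero, rescale the fibre so that $\max|p_n|^{1/n}=1$. The functions $R$ then form a compact family, and none of them is integrable at $0$. So there is $c_N>0$ such that the integral of $|R|$ over the unit disc still exceeds $2\pi$ after removing any set of area less than $c_N$. Undoing the scaling gives
$$\operatorname{area}(D_z)\ge c_N\max_n|p_n(z)|^{2/n}.$$
The volume of $D$ is fixed by the mass. Integrating over $\Sigma$ therefore bounds each $p_n$. ∎

## 7. Analysis

We prove Theorems 5 and 6. Local solutions are preserved by holomorphic changes of coordinates of Jacobian 1, such as the shears $w\mapsto w+f(z)$. They are also preserved by the rescalings $\phi\mapsto\phi(\lambda z,\mu w)/\lambda\mu$.

**Lemma 13.** *If the centre of a closed bidisc of radii $a,b$ lies in $\overline D$, then $\sup\phi\ge ab$ on the bidisc.*

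*Proof.* Centre the bidisc at $0$. The function $\frac ba|z|^2+\frac ab|w|^2$ solves the equation and is at least $ab$ on the boundary. If $\sup\phi<ab$, then (R1) puts $\phi$ below all small translates of this function. So $\phi$ vanishes near the centre. ∎

### 7.1. Flat free boundaries

Let $B_r=\{|z|<r,\ |w|<r^2\}$. We say that $\phi$ is *$\epsilon$-trapped by $\rho$* if
$$F(\rho-\epsilon)\le\phi\le F(\rho+\epsilon).$$
Give $z,\bar z$ weight 1 and $w,\bar w$ weight 2. Fix $k\ge2$, and let $\mathcal P$ be the space of real polynomials whose monomials have weights between $2$ and $k$. The norm of a polynomial is the sum of the moduli of its coefficients.

The linearization of $J$ at $\rho_0$ is
$$\mathcal Af=f_{z\bar z}+f_w+f_{\bar w}+(|z|^2+2\rho_0)f_{w\bar w}-2\operatorname{Re}(zf_{z\bar w}).$$
In the coordinates $z$, $y=\operatorname{Im}w$, $x=\sqrt{2\rho_0}$, and with $X=\partial_z+\frac i2\bar z\partial_y$, it becomes
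$$\mathcal A=\partial_x^2+\frac2x\partial_x+\frac{x^2}4\partial_y^2+\frac12(X\bar X+\bar XX).\tag{11}$$
This is the model Laplacian of [Biq], conjugated by $x$. We need two of its properties.

First, $\mathcal A$ maps $\mathcal P$ onto the polynomials of weight at most $k-2$. Indeed it lowers weights by 2, and for a monomial $M$ in $z,\bar z,y$,
$$\mathcal A(\rho_0^{j+1}M)=(j+1)(2j+3)\rho_0^jM\mod\rho_0^{j+1}.$$

Second, a bounded solution of $\mathcal Af=0$ on $B_1\cap\{\rho_0>0\}$ is smooth up to $\{\rho_0=0\}$, with local estimates in terms of $\sup|f|$. To see this, note that $xf$ is annihilated by the operator (11) without its term $\frac2x\partial_x$. Its odd extension is a distributional solution across $x=0$: both it and an odd test function are $O(x)$, so a cutoff at $|x|=\eta$ produces an error $O(\eta)$. Hörmander's theorem on sums of squares [Hör] makes it smooth. Then $f$ is smooth and even in $x$, hence smooth in $\rho_0$.

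Call a pair $(\rho,\epsilon)$, with $\rho\in\mathcal P$, *$\delta$-adapted* to $\phi$ if $\phi$ is $\epsilon$-trapped by $\rho$ on $B_1$ and
$$\epsilon\le\delta,\qquad\|\rho-\rho_0\|\le\delta,\qquad\|J(\rho)-1\|\le\delta\epsilon .$$

**Lemma 14.** *There is $C=C(k)$ with the following property. For every $\eta>0$ there is $\delta>0$ such that, if $(\rho,\epsilon)$ is $\delta$-adapted to a local solution $\phi$, then $\phi$ is $\eta\epsilon$-trapped on $B_{1/2}$ by $\rho+\epsilon f$. Here $f$ is smooth, $\|f\|_{C^{k+1}}\le C$, and $\mathcal Af=0$ on $\{\rho_0\ge0\}$.*

*Proof.* It suffices to take a sequence $(\phi_n,\rho_n,\epsilon_n)$ with $\delta\to0$, and to prove the conclusion along a subsequence.

On $\{\phi_n>0\}$ put $f_n=(F^{-1}(\phi_n)-\rho_n)/\epsilon_n$, so that $|f_n|\le1$. By (R4), $\phi_n\to F(\rho_0)$ smoothly on compact subsets of $B_1\cap\{\rho_0>0\}$. There $f_n$ solves a linear elliptic equation whose coefficients tend to those of $\mathcal A$ and whose right side tends to $0$. So a subsequence converges to a bounded solution of $\mathcal Af=0$. Extend $f$ smoothly to $\overline B_{3/4}$, with controlled norm.

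Fix a small $s>0$. For large $n$, the trapping is clear where $|\rho_0|\ge s$. Let $Z_0\in B_{1/2}$ satisfy $|\rho_0(Z_0)|<s$. On $O=B_{3/4}\cap\{|\rho_0|<s\}$ consider
$$b=s+C_1|Z-Z_0|^2+C_2(s-\rho_0).$$
Choose $C_1$ so that $b\ge1+|f|$ on $\overline O\cap\partial B_{3/4}$. Since $\mathcal A\rho_0=3$, we can then choose $C_2$ so that $\mathcal Ab\le-1-|\mathcal Af|$. Both constants are independent of $s$ and $Z_0$.

For large $n$, the functions $\rho^\pm=\rho_n+\epsilon_n(f\pm b)$ satisfy $J(\rho^+)<1<J(\rho^-)$. They are $C^2$-close to $\rho_0$, so the $F(\rho^\pm)$ are psh. We have $F(\rho^-)\le\phi_n\le F(\rho^+)$ on $\partial O$, and hence on $O$ by (R1). Since $b(Z_0)\le(1+2C_2)s$, it remains to take $s$ small. ∎

**Proposition 15.** *For each $m\ge1$ there are $\epsilon_m,C_m>0$ such that, if a local solution is $\epsilon$-trapped by $\rho_0$ on $B_2$ with $\epsilon\le\epsilon_m$, then*
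$$\|F^{-1}(\phi)-\rho_0\|_{C^m(D\cap B_{1/10})}\le C_m\epsilon .$$

*Proof.* Take $k=2m$.

*One step.* Suppose that $0\in\partial D$ and that $(\rho,\epsilon)$ is $\delta$-adapted. In this step, $C$ depends only on $k$. We choose $r$ small, and then $\delta\le r^{k+1}$ as in Lemma 14 with $\eta=r^{k+1}$.

Let $f_0$ be the Taylor polynomial of $f$ of weight $k$. Then $\mathcal Af_0=0$, and $\phi$ is $Cr^{k+1}\epsilon$-trapped by $\rho+\epsilon f_0$ on $B_{2r}$. Since $0\in\partial D$, we have $|f_0(0)|\le Cr^{k+1}$, so we may drop the constant term. Also
$$\|J(\rho+\epsilon f_0)-1\|\le C\delta\epsilon .$$

A shear $w\mapsto w+az$ with $|a|\le C\epsilon$ removes the terms of weight 1. By the surjectivity of $\mathcal A$ and the implicit function theorem, a correction in $\mathcal P$ of norm at most $C\delta\epsilon$ then removes the terms of weight at most $k-2$ from $J-1$. We obtain $\tilde\rho\in\mathcal P$ with $\|\tilde\rho-\rho\|\le C\epsilon$, which traps the sheared solution $\tilde\phi$ on $B_r$ with width $Cr^{k+1}\epsilon$.

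Fix $r$ with $Cr^{1/2}\le1$, and put
$$\phi'=r^{-3}\tilde\phi(rz,r^2w),\qquad\rho'=r^{-2}\tilde\rho(rz,r^2w),\qquad\epsilon'=r^{k-3/2}\epsilon .$$
Then $\phi'$ is $\epsilon'$-trapped by $\rho'$ on $B_1$, and
$$\|J(\rho')-1\|\le Cr^{k-1}\delta\epsilon\le\delta\epsilon',\qquad\|\rho'-\rho_0\|\le\|\rho-\rho_0\|+C\epsilon .$$

*Iteration.* Write a point of $D\cap B_{1/10}$ as $Z=(z_1,w_1+t)$, with $(z_1,w_1)\in\partial D$ and $0<t<\frac12$. The map $(z,w)\mapsto(z_1+z,\,w_1+w-\bar z_1z)$ changes $\rho_0$ by a constant of size at most $\epsilon$. After doubling $\epsilon$, we may therefore assume that $0\in\partial D$ and $Z=(0,t)$.

Starting from $(\rho_0,\epsilon)$ with $\epsilon$ small, the step can be repeated indefinitely, with widths $\epsilon_j=r^{j(k-3/2)}\epsilon$. The $j$-th coordinates are $r^{-j}z$ and $r^{-2j}(w-A_jz)$, where $|A_j|\le C\epsilon$. Let $P_j$ be $r^{2j}$ times the $j$-th polynomial, written in the original coordinates. Then
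$$\|P_{j+1}-P_j\|\le Cr^{(2-k)j}\epsilon_j=Cr^{j/2}\epsilon,$$
so $\|P_j-\rho_0\|\le C\epsilon$.

Choose $j$ with $r^2/2<r^{-2j}t\le1/2$. In the $j$-th coordinates, $Z$ is at a fixed distance from $\{\rho_0\le0\}$. There (R4) and the Schauder estimates bound the difference between $F^{-1}$ of the solution and the polynomial by $C\epsilon_j$ in $C^m$. In the original coordinates this gives, for $l\le m$,
$$|\nabla^l(F^{-1}(\phi)-P_j)(Z)|\le Cr^{2j-2jl}\epsilon_j\le C\epsilon.\qquad∎$$

*Proof of Theorem 5.* Consider a boundary point near which $\phi=F(\rho)$, with $\rho$ of class $C^2$ and $d\rho\ne0$. An affine change of Jacobian 1 moves the point to the origin and makes $\partial\rho=dw$ there. Then $J=1$ forces $\rho_{z\bar z}(0)=1$, and a shear $w\mapsto w+bz^2$ gives $\rho=\rho_0+o(|z|^2+|w|)$. So the dilates $r^{-3}\phi(rz,r^2w)$ converge to $F(\rho_0)$ as $r\to0$.

A local solution that is uniformly close enough to $F(\rho_0)$ on $B_3$ is $\epsilon$-trapped by $\rho_0$ on $B_2$. Indeed Lemma 13 makes it vanish on $\{\rho_0\le-\epsilon/2\}$, and elsewhere the inequalities follow from uniform closeness.

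After one fixed dilation, Proposition 15 with $m=3$ therefore applies to $\phi_k$ for all large $k$. In $\{\phi_k>0\}$ the gradient of $F^{-1}(\phi_k)$ is close to that of $\rho_0$, so this set is a Lipschitz epigraph. Hence $F^{-1}(\phi_k)$ extends to a $C^2$ defining function, with uniform bounds. This gives the $C^1$ convergence of the boundaries.

The first paragraph now applies to $\phi_k$ at each of its boundary points. Proposition 15, for every $m$, shows that the defining function is smooth up to the boundary. ∎

### 7.2. Monotone free boundaries

We assume the hypotheses of Theorem 6. The aim is to find a blow-up on which $\arg v$ is constant. Such a blow-up can be solved explicitly, and Theorem 5 then concludes.

All points are taken near the origin and all translations are small. Constants, including those implicit in $\approx$, depend only on $q_0$ and $\theta_0$. We write $(z,w)+t=(z,w+t)$. By (b), $\phi$ is nondecreasing in the directions of the sector $\Gamma=\{|\arg w|<\pi/2-\theta_0\}$ of each fibre. Put
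$$\hat g=g/\phi,\qquad\lambda=|v|,\qquad\mu=\phi/|v| ,$$
and let $d$ be the distance to $\{\phi=0\}$ within the fibre.

By (a), $\log\phi$ is Lipschitz for $\hat g$. By (c) and (5), $|dz|_{\hat g}+|dw|_{\hat g}\to0$ at the origin. So a $\hat g$-ball of fixed radius is relatively compact in $D$, and shrinks to the origin, when its centre tends to the origin.

For a small fixed $\epsilon$, the harmonic functions $\operatorname{Re}(e^{\pm i\epsilon}v)$ are positive. By (R2), $|d\log v|_{\hat g}\le C$. With (5) and (6), this gives
$$\phi\,\phi_{w\bar w}\approx\lambda^2,\qquad|dz|_{\hat g}\approx\lambda,\qquad|\partial_w|_{\hat g}\approx1/\mu .\tag{12}$$

**Lemma 16.** *Through each $P=(z_P,w_P)\in D$ passes the graph of a holomorphic function $f_P$, defined for $|z-z_P|<c_0\lambda(P)$, with the following properties. Put*
$$\phi_P(z,w)=\frac1{\lambda\mu}\,\phi\big(z_P+\lambda z,\ f_P(z_P+\lambda z)+\mu w\big),\qquad\lambda=\lambda(P),\ \mu=\mu(P).$$
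*Then, for $|z|<c_0$:*

1. *on $|w|<c_0$ we have $\frac12\le\phi_P\le2$ and $|\partial_w\phi_P|\approx1$, and the derivatives of $\phi_P$ of order at most 3 are bounded;*
2. *$\phi_P=0$ for $w\in-C-\Gamma$;*
3. *on $|w|\le A$ we have $\phi_P\le C(A)$, and at those points where also $d\ge1/A$, the quantities $\lambda,\mu$ of $\phi_P$ are bounded above and below in terms of $A$.*

*In particular, every point of $D$ is $b+t$, with $b$ on the boundary of its fibre and $t\approx d\approx\mu$.*

*Proof.* Work on a ball of small fixed radius about $P$ for the Ricci-flat metric $g/\phi(P)$. By (12), the form $dz/\lambda(P)$ and the vector field $\mu(P)\partial_w$ have norms $\approx1$ on it.

Each sub-ball of radius $s$ has volume at least $cs^4$. Indeed, lifting radial segments orthogonally to the fibres shows that it projects onto a disc of radius $cs\lambda(P)$, and that it contains a disc of radius $cs\mu(P)$ in each of these fibres. The volume form is a constant times $dV/\phi(P)^2$, so Fubini's theorem gives the bound.

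We claim that the curvature is uniformly bounded on the half ball. Otherwise, point-picking and rescaling give a complete nonflat Ricci-flat 4-manifold with Euclidean volume growth. It carries a nonconstant harmonic function with bounded gradient, obtained from $\operatorname{Re}z$. By [CN] and [BKN], such a manifold is asymptotic to the quotient of $\mathbb R^4$ by a nontrivial finite group acting freely on $S^3$. This group has no invariant linear form, so the harmonic function grows sublinearly. By (R2) it is constant, a contradiction.

The ball therefore has bounded geometry, and contains a holomorphic chart of uniform size in which the metric is uniformly equivalent to the Euclidean one [TY, Proposition 1.2]. The inverse function theorem, applied to $z/\lambda(P)$, gives $f_P$. By (12), the map defining $\phi_P$ sends a bidisc of uniform size into this chart. The Cauchy estimates then bound the complex Hessian of $\phi_P$, and (R3) gives property 1.

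By monotonicity, $\phi_P\le2$ for $w\in-\Gamma$. This sector contains a disc of radius $cR$ about $-R$. For a large fixed $R$, Lemma 13 gives $\phi_P(z,-R)=0$, after halving $c_0$. This proves property 2, and hence the last assertion.

For property 3, join $(z,w)$ to $(z,0)$ by a path in the fibre that first moves far in the positive direction. We can keep $d\ge c/A$ along it, so its $\hat g$-length is bounded by (12). The upper bound for $\phi_P$ at the other points follows by monotonicity. ∎

We must show that $\lambda$ decays at a definite rate towards the boundary. For $Z=(z,w)$ in the closure of the fibre $D_z$, and $t\ge C_1d(Z)$ with $t>0$, put
$$a(Z,t)=\log\frac{\operatorname{dist}(w-t,D_z)}t .$$
If $C_1$ is large, Lemma 16 and monotonicity give $-C\le a\le0$. For two such points in one fibre, $|a(Z,t)-a(Z',t)|\le C|Z-Z'|/t$. The next lemma says that this bounded quantity is strictly superharmonic along holomorphic graphs.

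**Lemma 17.** *Let $f$ be holomorphic on $|z-z_1|<\varrho$, with graph in $D$, and suppose that $t\ge C_1d$ along the graph. Put $P=(z_1,f(z_1)+t)$ and $a(z)=a((z,f(z)),t)$. Assume that $\lambda(P)/A\le\varrho\le c_0\lambda(P)$.*

*Then $\lambda(z,f(z)+t)\approx\lambda(P)$ for $|z-z_1|\le\varrho/2$. The mean of $a$ on the circle $|z-z_1|=\varrho/2$ is at most $a(z_1)-\delta$, where $\delta=\delta(A)>0$.*

*Proof.* We have $\mu(P)\approx t$. The holomorphic function $(f_P-f)/t$ equals 1 at $z_1$ and omits $-1-\Gamma$. By the Schwarz lemma it is bounded on the half disc. So Lemma 16(3) gives the first assertion.

It also shows that the local solution
$$\tilde\phi(z,w)=\frac2{\varrho t}\,\phi\big(z',\,f(z')-t+tw\big),\qquad z'=z_1+\varrho z/2,$$
is at most $CA$ on $\{|z|\le1,\ |w|\le3\}$. We regard $a$ as a function of the new variable $z$. Then $\tilde\phi$ vanishes for $|w|\le e^{a(z)}$.

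Let $\Theta$ be holomorphic on the unit disc, with $\log|\Theta|$ equal to the Poisson integral of $a$. Then $c\le|\Theta|\le1$. For $|\zeta|\le1$, the bounded subharmonic function $\tilde\phi(z,\zeta\Theta(z))$ has radial limit $0$ almost everywhere, so it vanishes. Hence $\tilde\phi=0$ for $|w|\le|\Theta(z)|$.

By (6) and (a), $\phi\,\phi_{w\bar w}\ge|v|^2/4$. This means that $\tilde\phi^{3/4}$ is subharmonic in each fibre. The maximum principle on annuli gives
$$\tilde\phi\le CA\,\big(\log^+|w/\Theta(z)|\big)^{4/3}.$$

Let $\epsilon=a(0)-\log|\Theta(0)|\ge0$. We must bound $\epsilon$ from below, and may assume $\epsilon\le\frac12$. Choose $(0,w_0)$ in the closure of $\{\tilde\phi>0\}$ with $|w_0|=e^{a(0)}$. Apply Lemma 13 to the sheared bidisc
$$|z|\le\tfrac12,\qquad|w-w_0\Theta(z)/\Theta(0)|\le s .$$
It gives $s/2\le CA(\epsilon+Cs)^{4/3}$ for every $s\le\frac12$. A small choice of $s$ forces $\epsilon\ge\delta(A)$. ∎

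**Lemma 18.** *There are $\alpha\in(0,1)$ and $C$ such that, for every point $b$ on the boundary of its fibre and all $0<t\le t'$,*
$$\lambda(b+t)\le C\,(t/t')^\alpha\,\lambda(b+t').$$

*Proof.* We first show that
$$\lambda(P)\le C_0\,\lambda(P+t)\quad\text{for }P\in D,\ t\ge0 .\tag{13}$$
For $t\le C\mu(P)$ this follows from (12). For larger $t$, apply Lemma 17 repeatedly to $f=f_P$, starting at $z_1=z_P$, with radii $\varrho_i=c_0\lambda(z_i,f(z_i)+t)$. At each step we find $z_{i+1}$ with
$$|z_{i+1}-z_i|=\varrho_i/2,\qquad a(z_{i+1})\le a(z_i)-\delta,\qquad\varrho_{i+1}\le C\varrho_i .$$
Since $a$ is bounded, the discs must leave the domain of $f_P$ after a bounded number of steps. Hence $\varrho_1\ge c\lambda(P)$, which is (13).

Call $(b,t)$ *$n$-slow* if $\lambda(b+2^nt)\le2C_0\lambda(b+t)$. By (13), it suffices to find one $n$ for which there is no $n$-slow pair near $(0,0)$. Suppose that there is no such $n$, and put
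$$\beta_n=\liminf\ \frac1n\sum_{j=1}^na(b,2^jt)\in[-C,0],$$
where the lower limit is over $n$-slow pairs tending to $(0,0)$.

Let $(b,t)$ be $kn$-slow. By (13), all the $\lambda(b+2^jt)$ with $0\le j\le kn$ are comparable. So, for a fixed $j_0$, Lemma 17 applies to $f=f_{b+t}$ at every scale $2^jt$ with $j_0\le j\le kn$. It applies with the same radius $\varrho=c\lambda(b+t)$ and the same $\delta$, independent of $k$ and $n$.

Sum over $j$, and choose a point $z'$ of the circle where the sum is at most its mean. Write $(z',f(z'))=b'+s$, with $b'$ on the boundary of its fibre and $s\approx t$. Changing the base point by $O(t)$ changes the $j$-th term by $O(2^{-j})$. Therefore
$$\sum_{j=1}^{kn}a(b',2^jt)\le\sum_{j=1}^{kn}a(b,2^jt)-kn\delta+C .$$
Also $\lambda(b'+2^jt)\approx\lambda(b+t)$ for $0\le j\le kn$.

Consider the $k$ pairs $(b',2^{in}t)$ with $0\le i<k$. If $l$ of them are not $n$-slow, then (13) shows that $\lambda$ grows by a factor at least $2^l/C_0$ over the whole range. So $l\le C$. Averaging over the remaining pairs gives
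$$\beta_n\le\beta_{kn}-\delta+C/k .$$
For a large fixed $k$, the sequence $\beta_{k^i}$ is then unbounded, a contradiction. ∎

From here on, constants may also depend on $\phi$, through Lemma 18, but not on $P$.

**Lemma 19.** *After decreasing $\alpha$, the functions $\phi_P$ satisfy*
$$\lambda+\mu+\phi\,(\phi_{z\bar z}+\phi_{w\bar w})\le C(A)\,\phi^\alpha$$
*at all points of $\{|z|<c_0,\ |w|\le A\}$ where they are positive.*

*Proof.* Write such a point as $b+t$, so that $t\le C$. By Lemmas 16(3) and 18, $\lambda\le Ct^\alpha$ and $\mu\approx t$.

Let $\kappa=\phi_{z\bar w}/\phi_{w\bar w}$. Under the normalization at a point $Z$, this quantity becomes $(\lambda/\mu)(\kappa+f_Z')$. So Lemma 16(1) gives $|\kappa_w|+|\kappa_{\bar w}|\le C/\lambda$. Integrate in the fibre, from $(z,0)$ to $b+C$ and then down to $b+t$. This gives
$$(\lambda|\kappa|)(b+t)\le Ct^\alpha+C\int_t^C\frac{\lambda(b+t)}{\lambda(b+s)}\,ds\le Ct^\alpha .$$
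The equation reads $\phi_{z\bar z}=1/\phi_{w\bar w}+|\kappa|^2\phi_{w\bar w}$. With (12),
$$\phi\,(\phi_{z\bar z}+\phi_{w\bar w})\approx\lambda^2+\mu^2+\lambda^2|\kappa|^2\le Ct^{2\alpha}.$$
Finally $|\partial_w\log\phi|=1/\mu\le C/t$, so $\phi\ge ct^C$. ∎

*Proof of Theorem 6.* Let $\theta=\arg v$, and let $\theta^-$ be its lower limit at the origin. Take $t_k\to0^+$, and put $\phi_k=\phi_{P_k}$ with $P_k=(0,t_k)$. In the new coordinates the origin becomes a point $Z_k$ of the fibre $z=0$, and the $Z_k$ are bounded.

By (a) and Lemma 19, the $\phi_k$ are locally uniformly Lipschitz. After passing to a subsequence, they converge to a local solution $\phi_\infty$ on $\{|z|<c_0\}$. By (R3) the convergence is smooth on $D_\infty=\{\phi_\infty>0\}$. By Lemma 13 we may assume $Z_k\to Z_\infty\in\partial D_\infty$. The set $D_\infty$ contains $\{w=0\}$ and is stable under $\Gamma$, so it is connected.

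*The limit $\theta_\infty$ is constant.* We have $\theta_\infty\ge\theta^-$ and $L\theta_\infty=0$. Suppose that $\theta_\infty\not\equiv\theta^-$. Then $\theta_\infty>\theta^-$ on $D_\infty$, by the strong maximum principle.

On $O=\{0<\phi_k<\epsilon,\ |Z-Z_k|<c_0/2\}$ consider
$$\psi=1-4|Z-Z_k|^2/c_0^2+C_2(\phi_k^\alpha-\epsilon^\alpha).$$
By Lemma 19, $L|Z-Z_k|^2\le C\phi_k^{\alpha-1}$. By (7) and (a), $L\phi_k^\alpha\ge c\phi_k^{\alpha-1}$. So $L\psi\ge0$ for a suitable $C_2$, independent of $k$ and $\epsilon$. Fix $\epsilon<1$ with $C_2\epsilon^\alpha\le\frac12$.

There is $\gamma>0$ such that, for large $k$, we have $\theta_k\ge\theta^-+\gamma$ on $\overline O\cap\{\phi_k=\epsilon\}$. On all of $O$ we have $\theta_k\ge\theta^--\epsilon_k$, where $0\le\epsilon_k\to0$. For $s>0$, the function
$$\theta_k-\theta^-+\epsilon_k-\gamma\psi-s\log\phi_k$$
is an $L$-supersolution by (6). It is nonnegative on $\partial O\cap\{\phi_k>0\}$, and it tends to $+\infty$ as $\phi_k\to0$. So it is nonnegative on $O$.

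Let $s\to0$, and then $Z\to Z_k$. We get $\theta^-\ge\theta^--\epsilon_k+\gamma/2$, which is false for large $k$. Hence $\theta_\infty\equiv\theta^-$.

*The limit is folded.* After a rotation of $w$, the function $\phi_\infty$ depends only on $z$ and $s=\operatorname{Re}w$. It is strictly convex in $s$ where it is positive. Its derivative $x=\partial_s\phi_\infty$ tends to $0$ at the free boundary by Lemma 19, and is at least $c$ at $s=0$. So the partial Legendre transform $\phi^*(z,x)=xs-\phi_\infty$ is defined for $0<x<c$, and it is $O(x)$.

The Monge–Ampère equation becomes
$$\phi^*_{z\bar z}+4\phi^*_{xx}=0,$$
which is the Gibbons–Hawking ansatz. By reflection, $\phi^*$ extends to a smooth odd function of $x$. The solution $\phi^*_{xx}$ of the same equation is positive for $x>0$ and vanishes at $x=0$. By Hopf's lemma,
$$\phi^*=x\,h(z)+x^3h_1(z,x^2),\qquad h_1(z,0)>0,$$
with $h,h_1$ smooth. Therefore
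$$s=\phi^*_x=h(z)+x^2h_2(z,x^2),\qquad\phi_\infty=x\phi^*_x-\phi^*=x^3h_3(z,x^2),$$
with $h_2,h_3$ smooth and positive near $x=0$. So $x^2$, and with it $\phi_\infty^{2/3}$, extends to a smooth defining function of $D_\infty$. Thus $Z_\infty$ is a fold point of $\phi_\infty$.

By Theorem 5, $Z_k$ is a fold point of $\phi_k$ for large $k$. This says that the origin is a fold point of $\phi$. ∎
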